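\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{obs}[theo]{Observation}
\newtheorem*{wedgethm}{Theorem~\ref{theo:wedges}}

\newcommand{\Ot}{\widetilde O}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Del}{Del}

\title{Computation of Eccentricities and Stretch Factors in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show how to find a farthest vertex for every vertex of an
  undirected planar graph with $n$ vertices and non-negative edge
  lengths in $O(n^{3/2}\log^4 n)$ expected total time.  This gives the
  diameter and the radius, for which the best previous bound was
  $\Ot(n^{5/3})$.  We describe each vertex by its distances to the
  vertices of a separator and lift these descriptions to pseudo-lines.
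  The search for the farthest vertex in a cell of an additively
  weighted Voronoi diagram then reduces to queries on lower envelopes.
  Combined with lower envelopes of cones, the same diagrams give the
  exact stretch factor of a planar geometric graph in
  $O(n^{5/3}\log^4 n)$ expected time.
\end{abstract}

\section{Introduction}

A county plans to build a fire station at one of the $n$ junctions of
its road network.  For each junction, the planners would like to know
the length of the longest drive that a crew stationed there might have
to make.  They may also ask which two junctions are served worst by the
roads, compared with their distance as the crow flies.

These are classical questions about a graph~$G$ with edge lengths and
shortest-path distance~$d$.  The \emph{eccentricity} of a vertex~$u$ is
$\max_v d(u,v)$.  The largest eccentricity is the \emph{diameter}
of~$G$, and the smallest is its \emph{radius}.  If the vertices are
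distinct points of a normed plane, then the \emph{stretch factor}
of~$G$ is $\max_{u\ne v} d(u,v)/\|u-v\|$.  All these numbers can be
read off the table of the $n^2$ distances.  We ask how much of this
table can be avoided when $G$ is planar.

\paragraph{Prior Work.}

Frederickson~\cite{fred} computes all distances in a planar graph in
$O(n^2)$ time.  Wulff-Nilsen~\cite{wn} saves almost a logarithmic
factor, both for the diameter and for the stretch factor.

Cabello~\cite{cab} was the first to lower the exponent for the
diameter.  He introduced additively weighted Voronoi diagrams on the
pieces of a planar graph and obtained $\Ot(n^{11/6})$ expected time,
where $\Ot$ hides logarithmic factors.  Gawrychowski et
al.~\cite{gkmsw} improved this in 2018 to $\Ot(n^{5/3})$, with a
deterministic algorithm that also handles directed graphs.  This is the
best bound we know of for weighted planar graphs, undirected ones
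included.  Faster algorithms exist for unweighted graphs whose diameter
is small or large~\cite{amw}, and for approximation~\cite{wy}.

The algorithm of~\cite{gkmsw} preprocesses a piece once for every
\emph{pair} of its boundary vertices.  The preprocessing serves two
purposes: building Voronoi diagrams, and finding the farthest vertex in
each cell.  Boneh et al.~\cite{boneh} showed that in undirected graphs,
with sites on one face, near-linear preprocessing suffices for the
first purpose.  The second remained an obstacle.

The stretch factor can be approximated efficiently~\cite{ns}.  Agarwal
et al.~\cite{detour} compute it exactly in near-linear time for paths,
trees, and cycles in the plane, by lifting vertices to cones.  Cabello
and Knauer~\cite{ck} extend this to graphs of bounded treewidth.  For
general planar graphs we know of no earlier bound of the form
$O(n^{2-\varepsilon})$.

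\paragraph{Results.}

We compute all eccentricities of an undirected planar graph in
$O(n^{3/2}\log^4 n)$ expected time (Theorem~\ref{theo:ecc}), and its
stretch factor in $O(n^{5/3}\log^4 n)$ expected time
(Theorem~\ref{theo:stretch}).  The output is always correct.

Our approach has a parallel in the work of Bhattacharya et al.~\cite{skyline}
on spatial skylines.  They compare $n$ points by their distances to $m$
locations.  A lifting map, which cancels a term common to all these
distances, turns the comparison into a question about a lower envelope
of cones.  They then handle the envelope through the spokes of a
compact Voronoi diagram~\cite{mks,biniaz}, so that the $m$ locations
cost only a factor $\log m$ per point.  We use this last step for the
stretch factor under polygonal norms.

In a planar graph, the vertices of a separator play the role of the
locations.  Seen from across the separator, a vertex matters only
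through its distances to them, and a farthest vertex can always be
found among those that are non-dominated when larger distances count as
better.  We lift each vertex by subtracting these distances from its
distance to one reference location.  The lifted vertices are
pseudo-lines, and their lower envelope costs polylogarithmic time per
vertex, however large the separator is.  One family of envelopes per
separator vertex then replaces the preprocessing for pairs.

Section~\ref{sec:prelim} puts the separators into a normal form.
Section~\ref{sec:views} describes the Voronoi diagram by triangles, by
spokes, and by lifted vertices, and Section~\ref{sec:algo} turns these
descriptions into the algorithm for eccentricities.
Section~\ref{sec:stretch} treats the stretch factor.

Several ingredients are known, and we prove them in the form we need.
The tree structure of the diagram and the use of tree traversals to
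find one's way in it are from~\cite{gkmsw,gmww}, and
Lemma~\ref{lem:face} is a simple version of the result
of~\cite{boneh}.  The non-interleaving property behind
Lemma~\ref{lem:pseudo} is familiar from metric compression~\cite{lp},
and envelopes of pseudo-lines were used for Monge matrices
in~\cite{kmns}.  Lemma~\ref{lem:emul} is due to Chang and
Ophelders~\cite{co}.  What is new is the reduction of the search in a
Voronoi cell to such envelopes, and the resulting bounds.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $G$ is a connected undirected plane graph with non-negative
edge lengths, and we work on the real RAM.  We use two standard facts.

\begin{obs}
  \label{obs:cross}
  (i) If a shortest path from $a$ to $x$ and a shortest path from $a'$
  to $x'$ have a common vertex, then
  $d(a,x')+d(a',x)\le d(a,x)+d(a',x')$.

  (ii) Let $x_1,x_2,x_3,x_4$ be vertices that lie in this order on the
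  boundary of a closed disk in which a graph is drawn.  A connected
  subgraph containing $x_1,x_3$ and a connected subgraph containing
  $x_2,x_4$ have a common vertex.
\end{obs}

We prepare a graph with $N$ vertices as follows.  We remove loops and
all but the shortest of any parallel edges.  We expand each vertex into
a path of zero-length edges so that all degrees are at most three, and
let one vertex of the path stand for the original.  The edges present
now are \emph{real}.  Finally, we triangulate the graph with
\emph{auxiliary} edges, each longer than all real edges together.
Distances are unchanged, and there are $O(N)$ vertices.  Let $\Lambda$
be larger than the total length of all edges.

For any $r\le N$ above a fixed constant, Klein et al.~\cite{kms}
compute in linear time a cover of the edges of such a triangulation by
$O(N/r)$ connected subgraphs, called \emph{pieces}.  Each piece has
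$O(r)$ vertices, $O(\sqrt r)$ \emph{boundary vertices} (vertices shared
with another piece), and $O(1)$ \emph{holes} (faces of the piece that
are not faces of the triangulation).

Every vertex or edge that does not belong to a piece~$P$ lies inside a
hole of~$P$.  A \emph{gate} of a hole~$H$ is an end of a real edge
inside~$H$ that is attached to a vertex of~$P$.  That vertex is a
boundary vertex and carries at most three gates, so $P$ has
$O(\sqrt r)$ gates.  The walk around~$H$ orders its gates cyclically.

A \emph{ringed graph} is a plane graph~$D$ with non-negative lengths,
possibly with parallel edges, that satisfies the following conditions.
\begin{itemize}
\item The outer face is bounded by a simple counterclockwise cycle
  $s_1,\dots,s_b$ with $b\ge3$, the \emph{ring}.  Every other face is a
  triangle with three distinct vertices.
\item The ring edges have length~$\Lambda>0$.  Every other edge at a
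  ring vertex has length at least~$b\Lambda$.
\end{itemize}
Shortest paths between ring vertices therefore stay on the ring.  We
call the indices $1,\dots,b$ \emph{sites}, take them modulo~$b$, and
write $d_i(v)$ for the distance from $s_i$ to~$v$ in~$D$.  A
\emph{weight vector} is a vector $w\in[0,\Lambda)^b$.  It defines the
functions $f_i(v)=w_i+d_i(v)$.

\begin{lem}
  \label{lem:ring}
  Let $H$ be a hole of a piece~$P$ that has a vertex inside.  In $O(N)$
  time we can build a ringed graph $D\supset P$ with $O(N)$ vertices
  and $b=O(\sqrt r)$ sites, and assign to each site~$i$ a boundary
  vertex~$\sigma_i$ of~$P$, such that the following holds.  If $u$ lies
  inside~$H$ and $w_i=d(u,\sigma_i)$, then every vertex $v$ of~$P$
  satisfies
  \[
  \min_i f_i(v)=b\Lambda+d(u,v).
  \]
  If site $i$ attains the minimum, then $d(\sigma_i,v)=d_i(v)-b\Lambda$
  and $d(u,v)=d(u,\sigma_i)+d(\sigma_i,v)$.
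\end{lem}
\begin{proof}
  Let $\Gamma$ be the connected graph that remains when everything
  inside~$H$ is deleted, drawn with $H$ as its outer face.  Let
  $\sigma_1,\dots,\sigma_b$ be the vertices of the gates of~$H$ in
  cyclic order, repeating a gate if necessary so that $b\ge3$.  Add a
  ring around~$\Gamma$ and join $s_i$ to~$\sigma_i$ at the gate.  Place
  a new vertex in every inner face and join it to all corners of that
  face.  All new edges outside the ring get length~$b\Lambda$.

  A path from $s_i$ to a vertex $v$ of~$\Gamma$ is shorter than
  $(b+1)\Lambda$ exactly if it starts with $s_i\sigma_i$ and then stays
  in~$\Gamma$.  Hence $d_i(v)=b\Lambda+d_\Gamma(\sigma_i,v)$, and
  \[
  f_i(v)-b\Lambda\;\ge\; d(u,\sigma_i)+d(\sigma_i,v)\;\ge\; d(u,v).
  \]
  A shortest path from $u$ to $v\in P$ uses only real edges.  Its last
  edge inside~$H$ ends in a gate~$i$, and the rest of the path lies
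  in~$\Gamma$.  So equality holds throughout for this~$i$, and then for
  every~$i$ that attains the minimum.
\end{proof}

Our basic problem is thus the following.  We are given a ringed graph
with $N$ vertices and a set~$Y$ of \emph{targets} that are not on the
ring.  For each of many weight vectors, we want a target that maximizes
$\min_i f_i(v)$.  Direct evaluation takes $\Theta(b|Y|)$ time per
weight vector.

\section{Views of a Voronoi diagram in a ringed graph}
\label{sec:views}

We look at the Voronoi diagram first as a triangulation, then as a set
of spokes, and finally as a set of queries on lifted targets.  The
terms are defined along the way, and the section ends with the proof of
the following statement.

\begin{wedgethm}
  For every weight vector, the targets split into $4b-6$ wedges, some
  possibly empty.  Each wedge belongs to an ordered pair $(i,t)$ of
  sites, and $i$ is a nearest site of all its targets.  The wedge
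  consists of the targets in an interval of the tour of~$T_i$ whose
  profiles with respect to~$i$ pass below a threshold at~$t$.  Tours
  and profiles do not depend on the weights, and two profiles with
  respect to the same site cross at most once.
\end{wedgethm}

\subsection{Cells and triangles}

For each site~$i$, fix a shortest-path tree~$T_i$ of~$D$ rooted
at~$s_i$.  Fix also a weight vector.  Site $i$ \emph{beats} site~$j$ at
a vertex~$v$ if $f_i(v)<f_j(v)$, or if $f_i(v)=f_j(v)$ and $i<j$.  For
a set $R$ of at least three sites, the \emph{$R$-color} of~$v$ is the
site of~$R$ that beats all other sites of~$R$ at~$v$.  The vertices of
color~$i$ form the \emph{cell} of~$i$.

\begin{obs}
  \label{obs:cell}
  (i) If $j$ beats $i$ at~$x$, then $j$ beats $i$ at every descendant
  of~$x$ in~$T_i$.

  (ii) For $i\in R$, the cell of~$i$ is a subtree of~$T_i$ that
  contains~$s_i$, and it meets the ring in a path.
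\end{obs}
\begin{proof}
  For a descendant $v$ of~$x$ we have $f_j(v)-f_i(v)\le f_j(x)-f_i(x)$,
  which gives~(i).  By~(i), the cell is closed under taking ancestors.
  It contains~$s_i$ because $f_i(s_i)<\Lambda\le f_j(s_i)$ for
  $j\ne i$.  Finally, the path in~$T_i$ to a ring vertex stays on the
  ring.
\end{proof}

An inner face is \emph{trichromatic} if its vertices have three
different colors.  We regard the sites as the corners of a convex
polygon, in ring order.

\begin{lem}
  \label{lem:del}
  The trichromatic faces have distinct triples of $R$-colors.  These
  triples form a triangulation $\Del(R)$ of the polygon with
  corners~$R$.
\end{lem}
\begin{proof}
  An inner face has zero, two, or three edges whose ends have different
  colors.  Join the midpoints of these edges by a curve if there are
  two, and by a tripod if there are three.  The resulting plane graph
  has $|R|$ leaves, all on the ring, and its nodes of degree three lie
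  in the trichromatic faces.  Since cells are connected, each region
  into which it cuts the disk contains exactly one cell.

  Every cell reaches the ring, so this graph is a forest.  If it has
  $c$ components, then it cuts the disk into $|R|-c+1$ regions.  There
  are $|R|$ cells, so $c=1$.  A plane tree with $|R|$ leaves on a
  circle and maximum degree three is dual to a triangulation of an
  $|R|$-gon, whose corners correspond to the regions.
\end{proof}

In particular, a triple $\tau$ of sites has exactly one face $F(\tau)$
that is trichromatic for the $\tau$-colors.  A site $l\notin\tau$
\emph{conflicts} with~$\tau$ if, at some vertex of~$F(\tau)$, it beats
the $\tau$-color of that vertex.

\begin{corr}
  \label{cor:conflict}
  A triple $\tau\subseteq R$ belongs to $\Del(R)$ if and only if no
  site of~$R$ conflicts with it.  In that case its trichromatic face
  is~$F(\tau)$.
\end{corr}
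\begin{proof}
  A face whose $R$-colors are the sites of~$\tau$ has the same
  $\tau$-colors, so it is~$F(\tau)$.  The vertices of $F(\tau)$ keep
  their colors when we pass from $\tau$ to~$R$ exactly if there is no
  conflict.
\end{proof}

\subsection{Tours and spokes}

Fix a site~$i$, and order the other sites as
$i+1\prec i+2\prec\dots\prec i-1$.  A \emph{dart} is an edge of~$D$
with a direction.  The \emph{tour} of~$T_i$ lists darts by a
depth-first traversal.  At the root, we list the outgoing darts
counterclockwise, from the ring dart towards~$s_{i+1}$ to the ring dart
towards~$s_{i-1}$.  At any other vertex, we list the outgoing darts
counterclockwise, starting after the dart to the parent and stopping
before it.  Whenever we list a tree dart to a child, we process that
child before continuing.  Let $\pos_i(e)$ be the position of the
dart~$e$ in the tour, and let $\pos_i(v)$ be the position of the tree
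dart from the parent of~$v$ to~$v$.

Let $i\in R$.  An \emph{exit} is a dart whose tail has color~$i$ and
whose head has another color, called the \emph{label} of the exit.  If
$v$ is not in the cell of~$i$, then the path in~$T_i$ to~$v$ contains
exactly one exit, which we denote by~$e(v)$.  The darts with tails in
the subtree below~$e(v)$ follow $e(v)$ in the tour as one block, and
none of these tails has color~$i$.

\begin{lem}
  \label{lem:order}
  The labels of the exits are non-decreasing along the tour, with
  respect to~$\prec$.  Moreover, consider a trichromatic face with
  colors $i$ and $t\prec t'$, and let $p$ be the position of its exit
  with label~$t'$.  Then every exit before position~$p$ has label
  $\preceq t$, and every other exit has label $\succeq t'$.
\end{lem}
\begin{proof}
  Contract the tree edges of the cell of~$i$.  By
  Observation~\ref{obs:cell}(ii) the result is again drawn in a disk,
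  with the contracted vertex on its boundary.  The exits leave this
  vertex counterclockwise in the order of the tour.  Take two exits
  with different labels, and continue each within the cell of its label
  to the ring vertex of that site.  The two paths share only their
  first vertex, so they reach the ring in the order in which they
  started.  This proves the first claim.

  The two exits of a trichromatic face are consecutive around their
  common tail, and neither leads to the parent.  So no other exit lies
  between them in the tour, and the second claim follows from the
  first.
\end{proof}

Now let $R$ be the set of all sites.  Let $t_1\prec\dots\prec t_k$ be
the neighbors of~$i$ in $\Del(R)$, so that $t_1=i+1$ and $t_k=i-1$.
For $1\le a<k$, let $p_a$ be the position of the exit with
label~$t_{a+1}$ on the face $F(\{i,t_a,t_{a+1}\})$.  We think of the
tree path to this face as a \emph{spoke}, and $p_a$ is all that we
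store about it.  Put $p_0=-\infty$ and $p_k=\infty$.  By
Lemma~\ref{lem:order}, $p_0<p_1<\dots<p_k$.  Between two consecutive
spokes, site~$i$ has only one competitor.

\begin{lem}
  \label{lem:spoke}
  A target $v$ with $p_{a-1}\le\pos_i(v)<p_a$ has color~$i$ if and only
  if $i$ beats~$t_a$ at~$v$.
\end{lem}
\begin{proof}
  If $v$ has color~$i$, then $i$ beats every other site at~$v$.
  Suppose it does not have color~$i$.  No dart after $e(v)$ and up to
  position $\pos_i(v)$ has a tail of color~$i$, so
  $p_{a-1}\le\pos_i(e(v))<p_a$.  By Lemma~\ref{lem:order}, the label
  of~$e(v)$ is~$t_a$.  (For $a=1$ and $a=k$ we use that $t_1$ is the
  first site and $t_k$ the last.)  So $t_a$ beats~$i$ at the head
  of~$e(v)$, and hence at~$v$ by Observation~\ref{obs:cell}(i).
\end{proof}

\subsection{Lifted targets}

We keep the site~$i$ fixed, and lift each target~$v$ to its
\emph{profile}, the function
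\[
\varphi_v(t)=d_i(v)-d_t(v),\qquad t\ne i.
\]
Site $i$ beats~$t$ at~$v$ exactly if
\begin{equation}
  \label{eq:below}
  \varphi_v(t)<w_t-w_i,\qquad\text{or}\qquad
  \varphi_v(t)=w_t-w_i \text{ and } i<t.
\end{equation}
We then say that the profile \emph{passes below} the threshold
$w_t-w_i$ at~$t$.  Some profile in a set does so exactly if the lower
envelope of the set does.

\begin{lem}
  \label{lem:pseudo}
  For any two targets $v,v'$, the sites $t\neq i$ with
  $\varphi_v(t)<\varphi_{v'}(t)$ form an interval of the order~$\prec$.
\end{lem}
\begin{proof}
  Let $g(t)=d_t(v)-d_t(v')$.  Then
  $\varphi_v(t)-\varphi_{v'}(t)=g(i)-g(t)$.  If the claim fails, there
  are sites $x\prec y\prec z$ with $g(x),g(z)>g(i)\ge g(y)$.  Take
  shortest paths from $s_x$ and $s_z$ to~$v'$, and from $s_i$ and $s_y$
  to~$v$.  By Observation~\ref{obs:cross}(ii), the path from some
  $a\in\{x,z\}$ meets the path from some $c\in\{i,y\}$.  By
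  Observation~\ref{obs:cross}(i),
  $d_a(v)+d_c(v')\le d_a(v')+d_c(v)$.  This says $g(a)\le g(c)$, a
  contradiction.
\end{proof}

The lemma also applies with $v$ and $v'$ exchanged.  So the difference
of two profiles changes sign at most once, zeros being ignored.  This
is what we mean by crossing at most once.

\begin{theo}
  \label{theo:wedges}
  For every weight vector, the targets split into $4b-6$ wedges, some
  possibly empty.  Each wedge belongs to an ordered pair $(i,t)$ of
  sites, and $i$ is a nearest site of all its targets.  The wedge
  consists of the targets in an interval of the tour of~$T_i$ whose
  profiles with respect to~$i$ pass below a threshold at~$t$.  Tours
  and profiles do not depend on the weights, and two profiles with
  respect to the same site cross at most once.
\end{theo}
\begin{proof}
  For each site $i$ and each neighbor~$t_a$, the \emph{wedge} is the
  set of targets~$v$ with $p_{a-1}\le\pos_i(v)<p_a$ that
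  satisfy~\eqref{eq:below} for $t=t_a$.  By Lemma~\ref{lem:spoke}, the
  wedges of~$i$ partition the targets of color~$i$.  A triangulated
  $b$-gon has $2b-3$ edges, and each edge gives two wedges.  The last
  claim is Lemma~\ref{lem:pseudo}.
\end{proof}

\section{Computing the eccentricities}
\label{sec:algo}

We first solve the problem for a ringed graph with $N$ vertices, and
then return to~$G$.  We begin by computing the trees~$T_i$, their
tours, and all values~$d_i(v)$, in $O(Nb\log N)$ time.  After that, a
color with respect to three sites can be evaluated in constant time.

\subsection{Finding the wedges}

\begin{lem}
  \label{lem:face}
  After $O(Nb\log N)$ preprocessing, we can find $F(\tau)$ in
  $O(\log^2N)$ time, for any weight vector and any triple~$\tau$.
\end{lem}
\begin{proof}
  Let $\tau=\{i,t,t'\}$, with $t\prec t'$ in the order of site~$i$.
  The duals of the edges outside~$T_i$ form a spanning tree of the
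  faces.  Its degree is at most three, because $T_i$ contains all ring
  edges but one.  We precompute a hierarchy of balanced edge separators
  of this dual tree, of depth $O(\log N)$, and jump pointers for~$T_i$.
  Removing the dual of an edge~$e$ separates the faces inside the
  fundamental cycle~$C_e$ from the other faces.  It therefore suffices
  to decide in $O(\log N)$ time whether $F(\tau)$ lies inside~$C_e$.

  If both ends of~$e$ have $\tau$-color~$i$, then so does all of~$C_e$.
  The other two cells are connected and reach the ring, so they have no
  vertex on or inside~$C_e$.  Hence $F(\tau)$ lies outside.

  Otherwise, let $q<q'$ be the positions of the two darts of~$e$.  Let
  $p$ be the unknown position of the exit of~$F(\tau)$ with label~$t'$.
  The tour walks around~$T_i$, starting in the outer face.  The corners
  of faces that it passes between positions $q$ and~$q'$ are exactly
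  the corners inside~$C_e$.  It passes a corner of $F(\tau)$ just
  before position~$p$.  So $F(\tau)$ is inside if and only if
  $q<p\le q'$.

  It remains to decide whether a dart of~$e$ comes before position~$p$.
  If its tail has color~$i$, then the dart is an exit, and by
  Lemma~\ref{lem:order} it comes before~$p$ exactly if its label
  is~$t$.  If its tail~$x$ has another color, we find $e(x)$ by binary
  search on the tree path to~$x$.  The dart lies in the block
  following~$e(x)$, and position~$p$ does not.  So the dart comes
  before~$p$ exactly if $e(x)$ does, that is, if $e(x)$ has label~$t$.
\end{proof}

\begin{lem}
  \label{lem:chew}
  Given a weight vector, the intervals and thresholds of all wedges can
  be found in $O(b\log^2N)$ expected time.
\end{lem}
\begin{proof}
  We follow Chew's algorithm for convex polygons~\cite{chew}.  We
  insert the sites in random order, maintaining $\Del(R)$ and the
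  face~$F(\tau)$ of each triangle.  The two ring neighbors of each site
  at the time of its insertion are found beforehand, by deleting the
  sites from a cyclic list in reverse order.

  Suppose $l$ is inserted between $x$ and~$y$.  By
  Corollary~\ref{cor:conflict}, the triangles that disappear are those
  in conflict with~$l$, and all new triangles contain~$l$.  The new
  triangles form a fan around~$l$.  So the old triangles that
  disappear, if any, form a polygon with side~$xy$.  We find them by a
  search starting at~$xy$, and join $l$ to the corners of this polygon.
  This takes $O(\deg l)$ conflict tests, each in constant time, and
  $O(\deg l)$ uses of Lemma~\ref{lem:face}.

  Given the set of sites inserted so far, the last one is uniformly
  random, so its expected degree is less than four.  At the end, the
  positions~$p_a$ are read off the faces.
\end{proof}

\subsection{Searching the wedges}

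To build envelopes we must find where two profiles cross.  Plain binary
search fails here: shortest paths merge, so two profiles can agree at
almost all sites.  We get around this by comparing strings.

\begin{lem}
  \label{lem:split}
  After $O(Nb\log N)$ preprocessing, the following takes $O(\log b)$
  time.  Given a site $i$ and two targets, name the targets $v$
  and~$v'$ and find a site~$t^*$ such that
  $\varphi_v(t)\le\varphi_{v'}(t)$ for all $t\preceq t^*$ and
  $\varphi_v(t)\ge\varphi_{v'}(t)$ for all $t\succ t^*$.
\end{lem}
\begin{proof}
  For each target~$v$, form the string of length~$2b$ whose $j$-th
  letter is $d_j(v)-d_{j+1}(v)$.  Replace the letters by their ranks,
  and preprocess all strings together for constant-time longest common
  extension queries~\cite{gusfield}.  The value $\varphi_v(t)$ is the
  sum of the letters from position~$i$ up to the letter of site~$t-1$.
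  So one query finds the first site~$t_0$ at which the two profiles
  differ.

  If there is none, any answer is correct.  Otherwise, name the targets
  so that $\varphi_v(t_0)<\varphi_{v'}(t_0)$.  By
  Lemma~\ref{lem:pseudo}, this strict inequality holds exactly on an
  interval that starts at~$t_0$.  We find its last site~$t^*$ by binary
  search.
\end{proof}

\begin{lem}
  \label{lem:env}
  For a site $i$ and a set $Z$ of targets, we can build in
  $O(|Z|\log^2b)$ time a structure that returns
  $\min_{v\in Z}\varphi_v(t)$ for any~$t$ in $O(\log b)$ time.
\end{lem}
\begin{proof}
  We use the folklore structure known as a Li Chao tree.  Take a
  balanced binary tree whose leaves are the sites $t\ne i$ in the
  order~$\prec$, and create its nodes only when they are needed.  Each
  node stores one target.  The invariant is that, for every~$t$, the
  minimum at~$t$ is attained on the path from the root to the leaf~$t$.

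  A new target is inserted at the root.  If it arrives at an empty
  node, it stays there.  At an occupied leaf we keep the better of the
  two targets.  At an occupied inner node we apply
  Lemma~\ref{lem:split} to the two targets.  The sites below at least
  one child lie entirely on one side of~$t^*$, so one of the two
  profiles is nowhere larger than the other on these sites.  We store
  that target at the node, and insert the other one at the other child.
  This preserves the invariant and visits $O(\log b)$ nodes.
\end{proof}

\begin{lem}
  \label{lem:query}
  A ringed graph with a set of targets can be preprocessed in
  $O(Nb\log^4N)$ time so that, for any weight vector, a target
  maximizing $\min_if_i(v)$ can be found in $O(b\log^3N)$ expected
  time.
\end{lem}
\begin{proof}
  For each site~$i$ we build a two-level range tree on the targets.
  The first level is ordered by $\pos_i(v)$, and the second
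  by~$d_i(v)$.  The sets at the second-level nodes have total size
  $O(N\log^2N)$, and we apply Lemma~\ref{lem:env} to each of them.

  Given a weight vector, we find the wedges by Lemma~\ref{lem:chew}.
  In a wedge belonging to $(i,t)$ we have $\min_jf_j(v)=w_i+d_i(v)$, so
  we need its target with the largest~$d_i(v)$.  The interval of the
  wedge is the union of $O(\log N)$ first-level nodes.  Below each of
  them, one envelope query at~$t$ tells whether a given second-level
  node contains a target satisfying~\eqref{eq:below}.  If the root of
  the second-level tree does, we descend from it, moving to the child
  with the larger values of~$d_i$ whenever that child contains such a
  target.  This takes $O(\log^3N)$ time per wedge.  By
  Theorem~\ref{theo:wedges}, the best target found is the answer.
\end{proof}

\subsection{The recursion}

Lemma~\ref{lem:query} handles pairs of vertices in different pieces.
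For pairs in the same piece we recurse.  Their shortest paths may leave
the piece, so we replace the inside of each hole by a small planar
graph.

\begin{lem}[\cite{co}]
  \label{lem:emul}
  Let a connected graph with non-negative lengths be drawn in a disk,
  with terminals $1,\dots,k$ in this order on the boundary.  From the
  distances $\rho(a,c)$ between the terminals we can build, in $O(k^2)$
  time, another such graph with $k(k+1)/2$ vertices and the same
  distances between the terminals.
\end{lem}
\begin{proof}
  For $a\le a'\le c\le c'$, shortest paths from $a$ to~$c$ and from
  $a'$ to~$c'$ meet.  Observation~\ref{obs:cross}(i), applied with
  either direction of the second path, gives
  \begin{align}
    \rho(a,c')+\rho(a',c)&\le\rho(a,c)+\rho(a',c'),\label{eq:k1}\\
    \rho(a,a')+\rho(c,c')&\le\rho(a,c)+\rho(a',c').\label{eq:k2}
  \end{align}
  Take the part of the square grid with vertices $(a,c)$ for
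  $1\le a\le c\le k$, and let $(a,a)$ be terminal~$a$.  Put
  $\gamma(a,c)=\frac12\bigl(\rho(1,a)+\rho(1,c)-\rho(a,c)\bigr)$.  The
  edges from $(a,c)$ to $(a,c+1)$ and to $(a+1,c)$ get the lengths
  \[
  h(a,c)=\gamma(a,c)-\gamma(a,c+1)\qquad\text{and}\qquad
  h'(a,c)=\gamma(a+1,c)-\gamma(a,c).
  \]
  By~\eqref{eq:k1}, $h(a,c)$ is non-decreasing in~$a$, and $h'(a,c)$ is
  non-increasing in~$c$.  Since $h(1,c)=0$, we have $h\ge0$.
  Inequality~\eqref{eq:k2} for $1\le a\le a+1\le c$ gives $h'\ge0$.

  For $i<j$, the grid path from $(i,i)$ straight to $(i,j)$ and
  straight on to $(j,j)$ has length
  $\gamma(i,i)+\gamma(j,j)-2\gamma(i,j)=\rho(i,j)$.  To see that no
  path is shorter, consider
  \[
  \psi(a,c)=\gamma(i,i)+\gamma(a,c)
  -2\gamma\bigl(\min(a,i),\max(c,i)\bigr).
  \]
  We have $\psi(a,c+1)-\psi(a,c)=-h(a,c)+2\eta$, where $\eta$ is $0$ or
  $h(\min(a,i),c)$, so that $0\le\eta\le h(a,c)$.  Likewise
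  $\psi(a+1,c)-\psi(a,c)=h'(a,c)-2\eta'$, where $\eta'$ is $0$ or
  $h'(a,\max(c,i))$, so that $0\le\eta'\le h'(a,c)$.  Thus $\psi$
  changes along each edge by at most the length of that edge.  Since
  $\psi(i,i)=0$ and $\psi(j,j)=\rho(i,j)$, the claim follows.
\end{proof}

Let $H$ be a hole of a piece~$P$ that has a gate.  Take the real edges
inside~$H$, and detach each gate from its vertex so that it becomes a
terminal of its own.  Join consecutive terminals by edges of
length~$\Lambda$ to make this graph connected.  We compute its terminal
distances with Dijkstra's algorithm and apply Lemma~\ref{lem:emul}.  We
draw the result in~$H$ in place of the former contents, and attach each
terminal to the vertex of its gate by an edge of length zero.

Doing this for all holes of~$P$ gives a connected plane graph~$G_P$.
It has $O(r)$ vertices, because $P$ has $O(\sqrt r)$ gates.  A shortest
path of~$G$ between vertices of~$P$ consists of edges of~$P$ and of
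paths from gate to gate inside holes.  Conversely, a path between
terminals in a detached graph is a walk in~$G$ or has length at
least~$\Lambda$.  So $G_P$ and $G$ have the same distances on the
vertices of~$P$.

We can now describe the algorithm.  Its input is a connected plane
graph with $N$ vertices, some of them \emph{marked}.  For each marked
vertex it returns a farthest marked vertex and the distance to it.
Initially all $n$ vertices are marked.  Let $K$ be a large constant.
If $N$ is below a constant depending on~$K$, we use brute force.
Otherwise we prepare the graph and divide it into pieces with
$r=\lceil N/K\rceil$.  Let $Y_P$ be the set of marked vertices of the
piece~$P$ that are not boundary vertices.
\begin{enumerate}
\item We run Dijkstra's algorithm from each of the $O(\sqrt N)$
  boundary vertices.  This handles all pairs that contain a boundary
  vertex.
\item For each piece~$P$ with $Y_P\neq\emptyset$ and each hole~$H$
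  of~$P$ with a vertex inside, we build the ringed graph of
  Lemma~\ref{lem:ring}.  We apply Lemma~\ref{lem:query} with
  targets~$Y_P$.  For each marked vertex~$u$ inside~$H$, we make one
  query with the weights $d(u,\sigma_i)$, which are known from step~1.
  This gives the vertex of~$Y_P$ farthest from~$u$.
\item For each piece~$P$, we recurse on~$G_P$ with the vertices
  of~$Y_P$ marked.
\end{enumerate}
A vertex of $Y_P$ lies inside a hole of every other piece.  So every
pair of marked vertices is considered in one of the steps, and each
marked vertex keeps the best candidate found for it.

Since $K$ is constant, there are $O(1)$ holes in total, each with
$O(\sqrt N)$ gates.  Apart from the recursive calls, the algorithm
therefore takes $O(N^{3/2}\log^4N)$ expected time.  For a constant~$c$
that does not depend on~$K$, there are at most $cK$ recursive calls,
each on at most $cN/K$ vertices.  The expected running time satisfies
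\[
T(N)\le cK\cdot T(cN/K)+O(N^{3/2}\log^4N).
\]
We choose $K$ so that $cK(c/K)^{3/2}\le1/2$, and obtain our main
result.

\begin{theo}
  \label{theo:ecc}
  The eccentricities of all vertices of a connected undirected planar
  graph with $n$ vertices and non-negative edge lengths, and hence its
  diameter and radius, can be computed in $O(n^{3/2}\log^4n)$ expected
  time.
\end{theo}

\section{Computing the stretch factor}
\label{sec:stretch}

We now assume that the edge lengths are positive and that the vertices
of~$G$ are distinct points of a normed plane.  The norm is Euclidean or
has a convex $m$-gon as its unit ball.  The planar embedding of~$G$
need not be related to these points.

A \emph{bundle} is a triple $(U,Z,\sigma)$ of two vertex sets and a
vertex such that $d(u,v)=d(u,\sigma)+d(\sigma,v)$ for all $u\in U$ and
$v\in Z$.  Its size is $|U|+|Z|$, and we store it together with the
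distances to~$\sigma$.  Grouping pairs in this way is an idea used
in~\cite{ck,igl}.

\begin{lem}
  \label{lem:bundles}
  In $O(n^{5/3}\log^2n)$ expected time we can compute bundles of total
  size $O(n^{5/3}\log^2n)$ such that every ordered pair of vertices
  lies in $U\times Z$ for one of them.
\end{lem}
\begin{proof}
  Prepare~$G$, divide it into pieces with $r=\lceil n^{2/3}\rceil$, and
  compute the distances from all boundary vertices.  For each
  vertex~$u$ of a piece~$P$, we output the bundle $(\{u\},V(P),u)$.
  Its distances are found by Dijkstra's algorithm within~$P$, started
  at~$u$ and with the true distances from~$u$ as initial values at the
  boundary vertices.

  For each hole~$H$ of~$P$ with a vertex inside, we take the ringed
  graph of Lemma~\ref{lem:ring}, with targets~$V(P)$.  For each of the
  $O(r)$ ordered pairs $(i,t)$ of sites, we build a two-dimensional
  range tree on the points $(\pos_i(v),\varphi_v(t))$.  Its canonical
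  sets have total size $O(r\log^2n)$.  By Theorem~\ref{theo:wedges}, a
  wedge belonging to $(i,t)$ is an orthogonal range, and hence a union
  of $O(\log^2n)$ canonical sets.

  For each $u$ inside~$H$, we find the wedges for the weights
  $d(u,\sigma_i)$ by Lemma~\ref{lem:chew}, and record~$u$ at their
  canonical sets.  Let $Z$ be a canonical set of the pair $(i,t)$, and
  let $U\neq\emptyset$ be the set of vertices recorded there.  By
  Lemma~\ref{lem:ring}, $(U,Z,\sigma_i)$ is a bundle and we know its
  distances.  These bundles cover all pairs $(u,v)$ with $u$ inside~$H$
  and $v$ in~$P$.

  Size and expected time are $O((n\sqrt r+r^2)\log^2n)$ for each of the
  $O(n/r)$ pieces.  Finally, we remove from all sets $U$ and~$Z$ the
  vertices that were added in the preparation.
\end{proof}

Fix a number $\kappa>0$ and a bundle $(U,Z,\sigma)$.  We lift each
$v\in Z$ to the cone
\[
C_v=\bigl\{(x,z)\in\mathbb R^2\times\mathbb R \bigm|
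z\ge\|x-v\|-d(\sigma,v)/\kappa\bigr\}.
\]
All these cones are translates of one cone.  For $u\in U$, we have
$d(u,v)>\kappa\|u-v\|$ exactly if the point $(u,d(u,\sigma)/\kappa)$
lies in the interior of~$C_v$.  So we only need to compare each such
point with the lower envelope of the cones.  This means locating~$u$ in
the Voronoi diagram of~$Z$ with additive weights $-d(\sigma,v)/\kappa$.

For a bundle of size~$k$, these locations take $O(k\log k)$ time under
the Euclidean norm, by Fortune's algorithm~\cite{fortune} and point
location.  For a polygonal norm, the sweep with spokes
of~\cite{biniaz,skyline} takes $O(k(\log k+\log m))$ time, after
$O(m\log m)$ preprocessing of the polygon, which is done only once.
Processing all bundles gives the set
\[
A(\kappa)=\{u\mid \mathrm{str}(u)>\kappa\},\qquad\text{where}\quad
\mathrm{str}(u)=\max_{v\ne u}\frac{d(u,v)}{\|u-v\|}.
\]

We start with $\kappa=\mathrm{str}(u)$ for an arbitrary vertex~$u$.
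While $A(\kappa)$ is not empty, we choose $u\in A(\kappa)$ uniformly at
random, compute $\mathrm{str}(u)$ with Dijkstra's algorithm, and make
it the new~$\kappa$.  Each round at least halves the expected size
of~$A(\kappa)$, so the expected number of rounds is $O(\log n)$.  The
final $\kappa$ is the stretch factor.  We have proved the following.

\begin{theo}
  \label{theo:stretch}
  Let $G$ be a connected undirected planar graph with positive edge
  lengths whose $n$ vertices are distinct points in the plane.  Its
  Euclidean stretch factor can be computed in $O(n^{5/3}\log^4n)$
  expected time.  For a norm whose unit ball is an $m$-gon, the
  expected time is $O(m\log m+n^{5/3}\log^3n\,\log(n+m))$.
\end{theo}

\section{Conclusions}

We have lowered the exponent for the diameter of an undirected weighted
planar graph from $5/3$ to~$3/2$, and the exponent for its stretch
factor from $2$ to~$5/3$.  Both results rest on the fact that between
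two spokes a Voronoi cell is cut out by a single competitor.  The first
also uses that the lifted targets are pseudo-lines, so that one lower
envelope serves all competitors at once.

Our recursion relies on symmetric lengths through
Lemma~\ref{lem:emul}, so we do not improve the bound of~\cite{gkmsw}
for directed graphs.  It would also be interesting to compute the
stretch factor in $\Ot(n^{3/2})$ time, which would call for searching
profiles and cones simultaneously.  For the diameter, our running time
matches, up to logarithmic factors, the size of the table of distances
from a separator to all vertices.  A substantially faster algorithm
would have to avoid writing down this table.

\end{document}
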